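\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Wiener algebras of Cantor sets]{On the approximation property for Wiener algebras of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the algebra of absolutely convergent Fourier series on the symmetric Cantor set of ratio $\xi$ fails the approximation property for every $\xi$ outside a set of Hausdorff dimension zero. For rational $\xi$ it has the property exactly when $1/\xi$ is an integer. This answers the question whether a separable space of classical analysis can fail the approximation property. We also obtain shift-invariant subspaces of $c_0(\Z)$ and of $\ell^p(\Z)$, $2<p<\infty$, without the property. The proof rests on a counterexample to spectral synthesis for vector-valued functions.
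\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the {\em approximation property} if its identity operator is a limit of finite rank operators, uniformly on compact sets. Every space with a Schauder basis has it. The first space without it was constructed by Enflo \cite{Enflo}, and further examples were built inside $c_0$ and $\ell^p$, $p\ne2$, see \cite{Davie,Sz78}. Some familiar spaces fail the property as well: the bounded operators on Hilbert space \cite{Sz81}, the Calkin algebra \cite{GS}, certain spaces of polynomials \cite{DM} and, according to a recent preprint \cite{LS}, the Hardy space $H^\infty$. None of these is separable. As far as we know, every separable example in the literature was either designed as a counterexample or derived from one. It is an old, if informal, question whether the property can fail for a separable space which analysts study for other reasons; for the history see \cite[\S5.7]{Pietsch} and \cite{DM}. We shall see that it fails for most members of a standard family from the theory of trigonometric series.

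The books \cite{KS,Kah70,Meyer} treat this family at length; here are the definitions. Let $\T=\R/\Z$ and $e_m(x)=e^{2\pi imx}$. The {\em Wiener algebra} $A(\T)$ consists of the functions $f=\sum\wh f(m)e_m$ with $\|f\|_A=\sum|\wh f(m)|<\infty$. For a compact set $K\subset\T$, the algebra $A(K)$ consists of their restrictions to $K$, with the quotient norm. Given $\xi\in(0,\frac12)$, put $\theta=1/\xi$ and consider the {\em symmetric Cantor set}
$$
E_\xi=\Bigl\{\frac12\sum_{k\ge1}\omega_k\xi^k:\ \omega_k=\pm1\Bigr\}\subset[-a,a],\qquad a=\frac{\xi}{2(1-\xi)}<\frac12,
$$
which we also view as a subset of $\T$. Independent fair signs $\omega_k$ define the Cantor--Lebesgue measure $\mu$ on $E_\xi$, with Fourier transform
$$
\wh\mu(t)=\int e^{-2\pi itx}\,d\mu(x)=\prod_{k\ge1}\cos(\pi t\xi^k).
$$

Harmonic analysis on $E_\xi$ depends on the arithmetic of $\theta$. A real algebraic integer $\theta>1$ whose other conjugates lie in the closed unit disc is a {\em Pisot number} if they all lie in the open disc, and a {\em Salem number} otherwise. By the Salem--Zygmund theorem, $E_\xi$ is a set of uniqueness precisely when $\theta$ is Pisot \cite{KS}. A set $K$ is said to obey {\em spectral synthesis} if every $f\in A(\T)$ vanishing on $K$ is a limit of functions vanishing near $K$. Herz \cite{Herz} proved this for the ternary set $E_{1/3}$, and Meyer \cite[Ch.\,VII]{Meyer} proved it whenever $\theta$ is Pisot. Herz's argument applies to every integer $\theta\ge3$ and produces finite rank operators on $A(E_\xi)$ which converge to the identity. Our main result is that for most other ratios no such operators exist.

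We also allow curved copies of $E_\xi$. Throughout, $K=\varphi(E_\xi)$ and $\nu=\varphi_*\mu$, where $\varphi:[-a,a]\to(-\frac12,\frac12)$ is a $C^2$ map with $\varphi'>0$.

\begin{theorem}\label{th-alg}
There is a set $\mathcal E\subset(0,\frac12)$ of Hausdorff dimension zero such that $A(K)$ fails the approximation property in each of the following cases:

{\bf (a)} $\varphi$ is the identity and $\xi\notin\mathcal E$;

{\bf (b)} $\varphi$ is the identity and $\theta$ is algebraic, but neither Pisot nor Salem;

{\bf (c)} $\xi$ is arbitrary and $\varphi''$ has no zeros.

\noindent For rational $\xi$, the algebra $A(E_\xi)$ has the approximation property if and only if $1/\xi$ is an integer.
\end{theorem}

Thus the Cantor set obtained by deleting middle thirds has an algebra with the approximation property. If one deletes middle quarters ($\xi=3/8$) or middle fifths ($\xi=2/5$), the algebra fails the property and so has no basis. The same happens if the ternary set is bent by $\varphi(x)=x+x^2$.

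There is a dual statement. For $p<\infty$ and $\wh\nu\in\ell^p(\Z)$, let $Y_p$ be the closed linear span in $\ell^p(\Z)$ of the shifts of the sequence $(\wh\nu(m))_{m\in\Z}$. Define $Y_\infty\subset c_0(\Z)$ in the same way when $\wh\nu\in c_0(\Z)$.

\begin{theorem}\label{th-shift}
{\bf (i)} In cases {\rm (a)--(c)} we have $\wh\nu\in c_0(\Z)$, and $Y_\infty$ fails the approximation property.

{\bf (ii)} Let $\varphi$ be the identity and $2<p<\infty$. There is $\xi_p<\frac12$ such that for Lebesgue-almost every $\xi\in(\xi_p,\frac12)$ we have $\wh\mu\in\ell^p(\Z)$, and $Y_p$ fails the approximation property.
\end{theorem}

This sharpens the theorem of Davie \cite{Davie}, whose subspaces of $c_0$ and $\ell^p$ come from a random construction. Ours are shift-invariant and are generated by a single explicit sequence, $\prod_k\cos(\pi m\xi^k)$. On the circle there is no such phenomenon: Fej\'er's means show that all translation-invariant subspaces of $C(\T)$ and of $L^p(\T)$, $p<\infty$, have the approximation property.

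Both theorems come from a failure of spectral synthesis with vector coefficients. For a Banach space $Y$, let $A(\T,Y)$ be the space of functions $G=\sum e_m\wh G(m)$ with $\wh G(m)\in Y$, normed by $\sum\|\wh G(m)\|_Y$. For $f\in A(\T)$ and a bounded sequence $y$ write
$$
\langle f,y\rangle=\sum_m\wh f(m)\,y(-m),
$$
so that $\langle f,\wh\sigma\rangle=\int f\,d\sigma$ for any measure $\sigma$. The {\em trace} of $G\in A(\T,Y_p)$ is
$$
\tr G=\sum_m\langle e_m,\wh G(m)\rangle .
$$

\begin{theorem}\label{th-synth}
Let $p=\infty$ in cases {\rm (a)--(c)}, or let $p,\xi,\varphi$ be as in Theorem~\ref{th-shift}{\rm (ii)}. Then there is $F\in A(\T,Y_p)$ such that
$$
F(x)=0\ \ \mbox{for all}\ x\in K,\qquad\mbox{and}\qquad\tr F=1.
$$
Its distance from any function in $A(\T,Y_p)$ vanishing near $K$ is at least one.
\end{theorem}

When $\theta$ is an integer, $E_\xi$ obeys synthesis with values in every Banach space, see Section 2. So the vector-valued form of Herz's theorem extends to no other rational ratio. We do not decide the classical question of {\em scalar} synthesis for non-Pisot $\theta$. Nor do we decide the approximation property of $A(E_\xi)$ for irrational Pisot numbers, for Salem numbers, or for transcendental $\xi\in\mathcal E$.

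\section{Proof of Theorems~\ref{th-alg} and \ref{th-shift} assuming Theorem~\ref{th-synth}}

We use Grothendieck's criterion \cite[Theorem 1.e.4]{LT}. If $X$ has the approximation property, and $x_m\in X$, $x_m^*\in X^*$ satisfy
$$
\sum\|x_m\|\,\|x_m^*\|<\infty,\qquad\sum x_m^*(x)\,x_m=0\ \ \mbox{for all}\ x\in X,
$$
then $\sum x_m^*(x_m)=0$.

Write $Y=Y_p$. The shifts of $\wh\nu$ are the sequences $\wh{e_m\nu}$, and they annihilate every $f\in A(\T)$ vanishing on $K$. Hence $\langle f,y\rangle$ is well defined on $A(K)\times Y$, and
$$
|\langle f,y\rangle|\le\|f\|_{A(K)}\|y\|_p .
$$
Put $y_m=\wh F(m)$. Then $\sum\|y_m\|_p<\infty$ and $\sum\langle e_m,y_m\rangle=1$.

For $f\in A(K)$, the series $\sum\langle f,y_m\rangle e_m$ converges in $A(K)$. Its value at $x\in K$ is $\langle f,F(x)\rangle=0$, so its sum is zero. By the criterion, $A(K)$ fails the approximation property.

Next, if $y=\wh{h\nu}$ for a trigonometric polynomial $h$, then
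$$
\sum_m\langle e_m,y\rangle\,y_m=\int_KF\,h\,d\nu=0 .
$$
Such $y$ are dense in $Y$, so the left side vanishes for all $y\in Y$. Thus $Y$ fails the approximation property too.

It remains to consider rational $\xi$. If $\theta$ is not an integer, then it is not an algebraic integer, and we are in case (b). For an integer $\theta\ge3$ we recall a version of Herz's argument. Here $2a\le\frac12$. For $x\in E_\xi$, let $x^{(n)}\in E_\xi$ be obtained by changing all the signs after the $n$-th one to $-1$. Then
$$
\theta^n(x^{(n)}+a)\in\Z,\qquad\theta^n(x-x^{(n)})\in[0,\tfrac12].
$$
Fix a smooth real $1$-periodic function $h$ with $h(u)=u$ near $[0,\frac12]$, and put $\pi_n(x)=x-\xi^nh(\theta^n(x+a))$. We have $\pi_n(x)=x^{(n)}$ on $E_\xi$. On a small neighbourhood $U_n$ of $E_\xi$, the map $\pi_n$ takes the same finitely many values. For $m\in\Z$, let $m'\in(-\theta^n/2,\theta^n/2]$ be congruent to $m$ modulo $\theta^n$, and define
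$$
Q_ne_m=e_{m-m'}(-a)\cdot e_{m'}\circ\pi_n .
$$
Then $Q_ne_m=e_m\circ\pi_n$ on $U_n$, and
$$
\|Q_ne_m\|_A\le\sup_{|s|\le1/2}\|e^{-2\pi ish}\|_A<\infty .
$$
For fixed $m$ and large $n$ we also have $\|Q_ne_m-e_m\|_A=\|e^{-2\pi im\xi^nh}-1\|_A$, which tends to zero.

Therefore, for any Banach space $X$, the maps $Q_n$ extend to uniformly bounded operators on $A(\T,X)$ which converge strongly to the identity, and $Q_nG=G\circ\pi_n$ on $U_n$. If $G$ vanishes on $E_\xi$, then $Q_nG$ vanishes on $U_n$; this is vector-valued synthesis. In the scalar case the $Q_n$ induce uniformly bounded finite rank operators on $A(E_\xi)$ converging strongly to the identity. Hence $A(E_\xi)$ has the approximation property. \qed

\bigskip

Theorem~\ref{th-synth} is proved in two steps. The first is an estimate for the measure $\nu$ multiplied by a few neighbouring digits. For $x=\varphi(\frac12\sum\omega_k\xi^k)\in K$ put $r_k(x)=\omega_k$. For a finite set $S$ of positive integers put $r_S=\prod_{k\in S}r_k$, with $r_\emptyset=1$.

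\begin{prop}\label{prop-sum}
Under the assumptions of Theorem~\ref{th-synth}, the sequence $\wh\nu$ belongs to $\ell^p(\Z)$, and to $c_0(\Z)$ if $p=\infty$. Moreover, for every $L\ge1$,
\begin{equation}\label{sum}
\sum_{n\ge1}\ \sum_{\emptyset\ne S\subset[n,n+L]}\|\wh{r_S\nu}\|_p<\infty .
\end{equation}
\end{prop}

The second step, in Section 5, builds $F$ from (\ref{sum}). As in \cite{Enflo,Davie}, it uses a telescoping series of traces. Here the terms of the series are small because a small difference of two points of $K$ restricts the digits of both.

\section{Modulated measures and their Fourier transforms}

We write $\|s\|$ for the distance from $s\in\R$ to $\Z$. Unless stated otherwise, constants $C,c>0$ may depend on $\xi,\varphi,p$ and $L$.

Suppose that the digits of $x,y\in K$ first differ at the index $j$, with $r_j(x)=1$ and $r_j(y)=-1$. The difference of their preimages in $E_\xi$ lies between $(1-2a)\xi^j$ and $(1+2a)\xi^j$. Hence
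\begin{equation}\label{sep}
c\,\xi^j\le x-y\le C\xi^j .
\end{equation}
In particular, an interval of length $O(\xi^N)$ has $\nu$-measure $O(2^{-N})$. The same holds for $\mu$. Put
$$
W(t)=\sum_{k\ge1}\|t\xi^k\|^2 .
$$

\begin{lemma}\label{lem-basic}
Let $S$ be a finite set of positive integers, $t\in\R$ and $N\ge0$. Then

{\bf (i)} $|\wh{r_S\nu}(t)|\le C|t|\xi^n$, provided that $\emptyset\ne S\subset[n,\infty)$;

{\bf (ii)} $|\wh{r_S\mu}(t)|\le e^{|S|}e^{-4W(t)}$;

{\bf (iii)} $\sum_{|m|\le\theta^N}|\wh{r_S\mu}(m)|^2\le C(\theta/2)^N$.
\end{lemma}

\begin{proof}
(i) Reversing one digit with index in $S$ preserves $\nu$, changes the sign of $r_S$, and moves each point by at most $C\xi^n$.

(ii) By independence of the digits,
$$
|\wh{r_S\mu}(t)|=\prod_{k\in S}|\sin\pi t\xi^k|\prod_{k\notin S}|\cos\pi t\xi^k| .
$$
Now use $|\cos\pi s|\le e^{-4\|s\|^2}$ and $|\sin\pi s|\le1\le e^{1-4\|s\|^2}$.

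(iii) The function $\Delta(u)=\max(0,1-4\theta^N\|u\|)$ on $\T$ has non-negative Fourier coefficients, and $\wh\Delta(m)\ge c\,\theta^{-N}$ for $|m|\le\theta^N$. So the sum is at most
$$
C\theta^N\iint\Delta(x-y)\,r_S(x)r_S(y)\,d\mu(x)\,d\mu(y)\le C\theta^N2^{-N}. \qedhere
$$
\end{proof}

\section{Proof of Proposition~\ref{prop-sum}}

We need lower bounds for $W$. Given $\tau\ge0$, write
\begin{equation}\label{round}
\tau\theta^j=q_j+\eps_j,\qquad q_j\in\Z,\quad|\eps_j|\le\tfrac12,\quad j\ge0 .
\end{equation}
Then
\begin{equation}\label{Wlow}
W(\tau\theta^N)\ge\sum_{j=0}^{N-1}\eps_j^2 .
\end{equation}

\subsection{The Erd\H{o}s--Kahane argument}
The next lemma is known. Part (i) goes back to Erd\H{o}s \cite{Erd} and Kahane \cite{Kah71}, see also \cite[\S6]{PSS}, and part (ii) to Kaufman \cite{Kauf}. We include the proof because we need the statements for $W$ rather than for $\wh\mu$.

\begin{lemma}\label{lem-EK}
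{\bf (i)} For $b>2$ and $\eta>0$ there is $\delta=\delta(b,\eta)>0$ with the following property. For all $\theta\in(2,b]$ outside a set of Hausdorff dimension at most $\eta$, we have $W(t)\ge\delta\log t$ for all sufficiently large $t$.

{\bf (ii)} For every $\theta>2$ there is $\delta>0$ such that, for all $N$, the set $\{t:\,|t|\le\theta^N,\ W(t)\le\delta N\}$ is covered by at most $C2^{N/2}$ unit intervals.
\end{lemma}

\begin{proof}
(i) In this part constants depend only on $b$. Let $\tau\in[1,\theta)$. Then $q_j\ge\tau\theta^j/2$. Substituting (\ref{round}) into $q_jq_{j+2}-q_{j+1}^2$ gives
$$
|q_{j+2}-q_{j+1}^2/q_j|\le C\max(|\eps_j|,|\eps_{j+1}|,|\eps_{j+2}|).
$$
Hence there are $M\ge1$ and $\rho>0$ such that, given $q_j$ and $q_{j+1}$, the integer $q_{j+2}$ has at most $M$ possible values, and at most one if the three errors are smaller than $\rho$. These values do not depend on $\theta$ or $\tau$.

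Suppose that $W(\tau\theta^N)\le\beta\rho^2N$. By (\ref{Wlow}), at most $\beta N$ indices $j<N$ have $|\eps_j|\ge\rho$. Choosing these indices first, we see that the number of possible sequences $(q_0,\dots,q_{N-1})$ is at most
\begin{equation}\label{count}
C\,M^{3\beta N}\sum_{i\le\beta N}\binom Ni\le C\,2^{\eta N/2},
\end{equation}
if $\beta=\beta(b,\eta)>0$ is small enough. Also $|\theta-q_{N-1}/q_{N-2}|\le C2^{-N}$. So the set $B_N$ of those $\theta\in(2,b]$ for which such a $\tau$ exists is covered by $C2^{\eta N/2}$ intervals of length $C2^{-N}$. It follows that $\limsup B_N$ has zero $\eta$-dimensional Hausdorff measure. Outside this set the claim holds with $\delta=\beta\rho^2/(2\log b)$.

(ii) Since $W$ is even, we may take $t=\tau\theta^N$ with $\tau\in[0,1]$. Now $\theta$ is fixed, and
$$
|q_{j+1}-\theta q_j|\le(\theta+1)\max(|\eps_j|,|\eps_{j+1}|).
$$
So the count (\ref{count}) applies again, with $\eta=1$ and constants depending on $\theta$. Each value of $q_{N-1}$ confines $t$ to an interval of length $\theta$.
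\end{proof}

For each integer $b\ge3$, intersect the exceptional sets of part (i) over $\eta=1,\frac12,\frac13,\dots$, and then take the union over $b$. Let $\mathcal E$ be the set of reciprocals of the resulting numbers. Then $\dim_H\mathcal E=0$, and
\begin{equation}\label{generic}
\liminf_{t\to\infty}W(t)/\log t>0\qquad\mbox{for all}\ \xi\notin\mathcal E .
\end{equation}

\subsection{Algebraic ratios}
Bounds of the form $\wh\mu(t)=O((\log t)^{-\gamma})$ were proved by Kershner \cite{Ker} for rational non-integer $\theta$, and by Bufetov and Solomyak \cite{BS} for algebraic integers which are neither Pisot nor Salem. As in \cite{BS}, we count the indices at which $(q_j)$ violates the linear recurrence attached to $\theta$. An unspecified $\gamma>0$ would not give (\ref{sum}), so we add the Subspace Theorem, used as in the theory of sums of $S$-units \cite{Ev}. We need it in the following form, due to Schmidt and Schlickewei; see \cite[\S7.2]{BG}.

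\begin{theorem}\label{th-subspace}
Let $\F$ be a number field, with absolute values normalized so that the product formula holds. Let $\Sigma$ be a finite set of places containing the archimedean ones, and let $r\ge1$ and $\eps>0$. For $v\in\Sigma$, let $L_{v,0},\dots,L_{v,r}$ be linearly independent linear forms on $\F^{r+1}$. Then the non-zero vectors $z=(z_0,\dots,z_r)$ of $\Sigma$-integers with
$$
\prod_{v\in\Sigma}\prod_{i=0}^r|L_{v,i}(z)|_v<\Bigl(\prod_{v\in\Sigma}\max_i|z_i|_v\Bigr)^{-\eps}
$$
lie in finitely many proper subspaces of $\F^{r+1}$.
\end{theorem}

\begin{lemma}\label{lem-algebraic}
If $\theta$ is algebraic and is neither Pisot nor Salem, then $W(t)/\log\log t\to\infty$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\F=\mathbb Q(\theta)\subset\R$, and let $v_0$ be the place given by this inclusion. The hypothesis means that $|\theta|_{v_1}>1$ at some place $v_1\ne v_0$. Let $\Sigma$ consist of the archimedean places and those with $|\theta|_v\ne1$. Then $\prod_{v\in\Sigma}|\theta|_v=1$. Factor the minimal polynomial of $\theta$ over $\Z$ as
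$$
P(X)=\sum_{i=0}^d\alpha_iX^i=(X-\theta)\sum_{i=0}^{d-1}\beta_iX^i,\qquad\beta_i\in\Z[\theta].
$$
For $\tau\in[1,\theta)$, with the notation (\ref{round}), put
$$
u_j=\sum_{i=0}^{d-1}\beta_iq_{j+i},\qquad D_j=\sum_{i=0}^d\alpha_iq_{j+i}=-\sum_{i=0}^d\alpha_i\eps_{j+i}.
$$
The $u_j$ are $\Sigma$-integers, the $D_j$ are bounded rational integers, and
\begin{equation}\label{rec}
u_{j+1}=\theta u_j+D_j .
\end{equation}
For an embedding $\sigma:\F\to\mathbb C$ we have $\sigma(u_j)=\tau\theta^j\sum_i\sigma(\beta_i)\theta^i+O(1)$. The last sum equals $P'(\theta)\ne0$ if $\sigma$ is the inclusion. Otherwise it equals $P(\theta)/(\theta-\sigma\theta)=0$. At finite places $|q_j|_v\le1$. Hence, uniformly in $\tau$ and $j$,
\begin{equation}\label{sizes}
u_j=P'(\theta)\tau\theta^j+O(1),\qquad|u_j|_v\le C\ \ \mbox{for}\ v\in\Sigma\setminus\{v_0\}.
\end{equation}

Fix an integer $R\ge2$ with $|\theta|_{v_1}^{R-1}\ge e\,|\theta|_{v_0}$. We claim that
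\begin{equation}\label{window}
\#\{j\in[k,Rk):\,D_j\ne0\}\to\infty\quad\mbox{as}\ k\to\infty,\ \mbox{uniformly in}\ \tau .
\end{equation}
Suppose that this number stays bounded along a sequence of pairs $(k,\tau)$ with $k\to\infty$. Put $m=Rk$. By (\ref{rec}),
$$
u_m=\theta^{m-k}u_k+\sum_{j=k}^{m-1}D_j\theta^{m-1-j}.
$$
In the sum, keep the non-zero terms and the term $j=m-1$. Pass to a subsequence along which the number of these terms and their coefficients are constant, and each difference of two exponents is either constant or tends to infinity in modulus. Merge the terms whose exponents have constant differences. We obtain
$$
u_m=z_0+\sum_{i=1}^rc_iz_i,\qquad z_0=\theta^{m-k}u_k,\quad z_i=\theta^{n_i},
$$
with fixed $r\ge1$ and $c_i\in\F$, where $0\le n_i<m-k$ and $|n_i-n_{i'}|\to\infty$ for $i\ne i'$.

Let $L_{v,i}$ be the coordinate forms, except that $L_{v_1,0}(z)=z_0+\sum c_iz_i$. The coordinates $z_1,\dots,z_r$ contribute the factor $1$ to the double product. By (\ref{sizes}),
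$$
\prod_{v\in\Sigma}\prod_{i=0}^r|L_{v,i}(z)|_v=|u_m|_{v_1}\prod_{v\in\Sigma\setminus\{v_1\}}|\theta^{m-k}u_k|_v\le C\,|\theta|_{v_1}^{k-m}|\theta|_{v_0}^k\le Ce^{-k}.
$$
On the other hand, $\prod_{v\in\Sigma}\max_i|z_i|_v\le e^{C_1k}$ for a constant $C_1$. Theorem~\ref{th-subspace} with $\eps=1/(2C_1)$ shows that infinitely many of the vectors $z$ satisfy one non-trivial linear equation over $\F$. But as real numbers $|z_0|\asymp\theta^m$ and $z_i=\theta^{n_i}$. Hence, for any two coordinates, the ratio of the smaller modulus to the larger tends to zero. The largest coordinate which occurs in the equation cannot be cancelled by the others. This contradiction proves (\ref{window}).

Now let $t=\tau\theta^N$. Applying (\ref{window}) with $k=R,R^2,\dots$, we find that the number of $j<N-d$ with $D_j\ne0$, divided by $\log N$, tends to infinity. For each such $j$, one of $|\eps_j|,\dots,|\eps_{j+d}|$ is at least $1/\sum|\alpha_i|$. The lemma follows from (\ref{Wlow}).
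\end{proof}

\subsection{Proof of Proposition~\ref{prop-sum}}
Let $S\subset[n,n+L]$. For each $n$ there are only $2^{L+1}$ such sets. If $S\ne\emptyset$, then Lemma~\ref{lem-basic}(i) gives
\begin{equation}\label{low}
|\wh{r_S\nu}(t)|\le C\theta^{-n/2}\qquad\mbox{for}\ |t|\le\theta^{n/2}.
\end{equation}
For larger $t$ we use decay estimates which are uniform in $S$. They hold for $S=\emptyset$ as well, and this gives the assertions about $\wh\nu$.

\medskip
{\em Cases {\rm (a)} and {\rm (b)}, $p=\infty$.} By (\ref{generic}) or Lemma~\ref{lem-algebraic}, we have $W(t)\ge\log\log|t|$ for large $|t|$. Lemma~\ref{lem-basic}(ii) gives $|\wh{r_S\mu}(t)|\le C(\log(2+|t|))^{-4}$. Together with (\ref{low}), this yields $\|\wh{r_S\mu}\|_\infty\le Cn^{-4}$ for $S\ne\emptyset$, and (\ref{sum}) follows.

\medskip
{\em Case {\rm (c)}, $p=\infty$.} We follow Kaufman's linearization \cite{Kauf}. Let $\theta^{3N}\le|t|<\theta^{3N+3}$. Write a $\mu$-random point as $x=x'+\xi^{2N}x''$, where $x'=\frac12\sum_{k\le2N}\omega_k\xi^k$. Then $x''$ is independent of $x'$ and has law $\mu$. By Taylor's formula,
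$$
t\varphi(x)=t\varphi(x')+s(x')\,x''+O(\theta^{-N}),\qquad s(x')=t\xi^{2N}\varphi'(x').
$$
Integrating in $x''$ first and using Lemma~\ref{lem-basic}(ii), we get
$$
|\wh{r_S\nu}(t)|\le C\,\mathbb E\,e^{-4W(s(x'))}+C\theta^{-N}.
$$
We have $|s(x')|\le\theta^{N+N_0}$ for a constant integer $N_0$. Since $|\varphi''|\ge c$, the function $s$ is monotone with $|s'|\ge c\,\theta^N$. Thus $s(x')$ falls into a given unit interval with probability at most $C2^{-N}$. By Lemma~\ref{lem-EK}(ii), the event $W(s(x'))\le\delta N$ has probability at most $C2^{-N/2}$. Hence
$$
|\wh{r_S\nu}(t)|\le C(2^{-N/2}+e^{-4\delta N})\le C|t|^{-\gamma}
$$
for some $\gamma>0$. In view of (\ref{low}), the terms of (\ref{sum}) decay exponentially.

\medskip
{\em The case $2<p<\infty$.} Apply Lemma~\ref{lem-EK}(i) with $b=3$ and $\eta=\frac12$, and then Lemma~\ref{lem-basic}(ii). We obtain an {\em absolute} constant $\gamma\in(0,1]$ such that $|\wh{r_S\mu}(t)|\le C(1+|t|)^{-\gamma}$ for almost every $\theta\in(2,3]$. Take such a $\theta$ with
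$$
\lambda:=(\theta/2)\,2^{-\gamma(p-2)}<1;
$$
this condition and $\theta\le 3$ determine $\xi_p$. Split $\Z$ into the blocks $I_0=\{|m|\le1\}$ and $I_N=\{\theta^{N-1}<|m|\le\theta^N\}$, $N\ge1$. For $S\ne\emptyset$, the last estimate and (\ref{low}) give $|\wh{r_S\mu}(m)|\le C2^{-\gamma\max(N,n/2)}$ on $I_N$. By Lemma~\ref{lem-basic}(iii),
$$
\|\wh{r_S\mu}\|_p^p\le C\sum_{N\ge0}(\theta/2)^N2^{-\gamma(p-2)\max(N,n/2)}\le C(n+1)\lambda^{n/2}.
$$
This implies (\ref{sum}). The same computation with $S=\emptyset$ and $n=0$ shows that $\wh\mu\in\ell^p(\Z)$. \qed

\section{Proof of Theorem~\ref{th-synth}}

Write $Y=Y_p$. For a bounded bilinear form $B$ on $A(K)\times Y$ and $G\in A(\T,Y)$, put
$$
B(G)=\sum_mB(e_m,\wh G(m)).
$$
The trace corresponds to $B=\langle\cdot,\cdot\rangle$, and $|\tr G|\le\|G\|_{A(\T,Y)}$.

\begin{lemma}\label{lem-near}
If $G$ vanishes near $K$, then $B(G)=0$.
\end{lemma}

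\begin{proof}
Choose $\chi\in C^\infty(\T)$ with $\chi=1$ on $K$ and $\chi G=0$. In $A(K)$ we have $e_m=\chi e_m=\sum_l\wh\chi(l-m)e_l$. By absolute convergence,
$$
B(G)=\sum_lB\Bigl(e_l,\sum_m\wh\chi(l-m)\wh G(m)\Bigr)=\sum_lB\bigl(e_l,\wh{\chi G}(l)\bigr)=0. \qedhere
$$
\end{proof}

So the last assertion of the theorem will follow from $\tr F=1$.

The function $F$ is assembled from the following pieces. Let $w$ be a locally constant function on $K$. It is the restriction of a smooth function, so $\wh{w\nu}$ is an absolutely convergent combination of shifts of $\wh\nu$ and belongs to $Y$. For $k\in A(\T)$ define
$$
G[k,w](x)=\sum_m\wh k(m)\,e_m(x)\,\wh{e_{-m}w\nu}\ \in Y .
$$
Thus $G[k,w](x)$ is the sequence of Fourier coefficients of the measure $k(x-y)w(y)\,d\nu(y)$. Shifts are isometries of $Y$, and therefore
\begin{equation}\label{piece}
\|G[k,w]\|_{A(\T,Y)}=\|k\|_A\,\|\wh{w\nu}\|_p,\qquad\tr G[k,w]=k(0)\int w\,d\nu .
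\end{equation}

Fix a smooth function $\psi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Write
$$
\psi(u)-\psi(\theta u)=\kappa^+(u)+\kappa^-(u),
$$
where $\kappa^\pm$ is smooth and supported in $\pm[\xi/2,1]$. For $n\ge1$, let $k_n$ and $\kappa_n^\pm$ be the $1$-periodic functions equal to $\psi(\theta^nu)$ and $\kappa^\pm(\theta^nu)$ for $|u|\le\frac12$. Then
\begin{equation}\label{tele}
k_n-k_{n+1}=\kappa_n^++\kappa_n^-,
\end{equation}
and $\kappa_n^\pm$ is supported in $J_n^\pm=\pm[\xi^{n+1}/2,\xi^n]$. The norms $\|k_n\|_A=\sum_m\xi^n|\wh\psi(m\xi^n)|$ are bounded, since $\wh\psi$ decays rapidly. The same is true of $\|\kappa_n^\pm\|_A$.

Let $n$ be so large that $\xi^n<1-\diam K$. For $x,y\in K$, the relation $x-y\in J_n^\pm$ then holds modulo $1$ only if it holds in $\R$. Suppose that $x-y\in J_n^+$, and let $j$ be the first index at which the digits of $x$ and $y$ differ. By (\ref{sep}), we have $r_j(y)=-1$ and $|j-n|\le L$, where the integer $L$ depends only on $\xi$ and $\varphi$. If $x-y\in J_n^-$, the same holds with $r_j(y)=1$. Fix $n_0>L$ with $\xi^{n_0}<1-\diam K$, and for $n\ge n_0$ put
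$$
Z_n^\pm=\{y\in K:\ r_j(y)=\pm1\ \mbox{for all}\ j\in[n-L,n+L]\}.
$$
We have shown that in $\T$
\begin{equation}\label{disjoint}
(Z_n^\pm+J_n^\pm)\cap K=\emptyset .
\end{equation}

This lets us change the weight on $Z_n^\pm$ at will, without affecting $G[\kappa_n^\pm,1]$ near $K$. We use this freedom to remove the constant term of the weight. Put
$$
w_n^\pm=1-\prod_{j=n-L}^{n+L}(1\pm r_j)=-\sum_{\emptyset\ne S\subset[n-L,n+L]}(\pm1)^{|S|}\,r_S .
$$
The function $1-w_n^\pm$ is supported in $Z_n^\pm$. Hence $G[\kappa_n^\pm,1]-G[\kappa_n^\pm,w_n^\pm]$ vanishes outside the compact set $Z_n^\pm+J_n^\pm$, and by (\ref{disjoint}) it vanishes near $K$. On the other hand, (\ref{piece}) and Proposition~\ref{prop-sum}, with $2L$ in place of $L$, give
$$
\sum_{n\ge n_0}\|G[\kappa_n^\pm,w_n^\pm]\|_{A(\T,Y)}<\infty .
$$
We can therefore define
$$
F=G[k_{n_0},1]-\sum_{n\ge n_0}\bigl(G[\kappa_n^+,w_n^+]+G[\kappa_n^-,w_n^-]\bigr)\ \in A(\T,Y).
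$$
Since $k_{n_0}(0)=1$ and $\kappa_n^\pm(0)=0$, formula (\ref{piece}) gives $\tr F=1$.

Let $F_N$ be defined like $F$, with the sum restricted to $n<N$. By (\ref{tele}),
\begin{equation}\label{partial}
F_N-G[k_N,1]\quad\mbox{vanishes near}\ K .
\end{equation}
So for $x\in K$ every entry of the sequence $F_N(x)$ is bounded in modulus by
$$
\int k_N(x-y)\,d\nu(y)\le C2^{-N}.
$$
As $F_N(x)\to F(x)$ in $Y$, we conclude that $F(x)=0$. This proves Theorem~\ref{th-synth}. \qed

\begin{remark}
The spaces $A(K)$ and $Y$ even fail the {\em compact} approximation property, in which finite rank operators are replaced by compact ones. Indeed, let $U$ be a compact operator on $A(K)$ or on $Y$. Put $B_U(f,y)=\langle Uf,y\rangle$ or $B_U(f,y)=\langle f,Uy\rangle$, respectively. The number $\beta_m=B_U(e_m,\wh{e_{-m}\nu})$ is the entry with index $\pm m$ of a sequence which stays in a fixed compact subset of $c_0(\Z)$. Hence $\beta_m\to0$ as $|m|\to\infty$. By Lemma~\ref{lem-near} and (\ref{partial}),
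$$
B_U(F)=\lim_{N\to\infty}\sum_m\wh k_N(m)\beta_m=0,
$$
because the $\wh k_N$ are bounded in $\ell^1$ and tend to zero uniformly. The linear functional $U\mapsto B_U(F)$ is defined for all bounded operators and is continuous for uniform convergence on compact sets \cite[Proposition 1.e.3]{LT}. It vanishes on the compact operators and equals $1$ at the identity.
\end{remark}

\end{document}
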